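\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\er{\mathbb R}
\def\H{\mathcal H}
\def\A{\mathcal A}
\def\K{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}
\title[A characterization of d.c.\ functions]{A characterization of d.c.\ functions and convex domination of curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
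We show that a locally Lipschitz function on $\er^d$ is d.c.\ (a difference of convex functions) if and only if it is Monge-Amp\`ere after the addition of any convex function. This is the converse of a theorem of Pokorn\'y and Rataj. We also answer Alexandrov's question of how to recognize d.c.\ functions intrinsically: they are the functions whose slope has uniformly bounded weighted variation along the edges of polyhedral convex functions. Both results follow from one domination principle. The same principle bounds the total variation of all curvature measures of a closed Riemannian manifold in terms of its dimension, upper bounds on sectional curvature and volume, and a lower bound on the injectivity radius.
\end{abstract}

\maketitle

\section{Introduction}

The curvature of a singular set is carried by its normal cycle. For the graph of a Lipschitz function $f$, the corresponding object is an integral current $[df]$ which replaces the graph of the gradient. Fu \cite{Fu1} called $f$ \emph{Monge-Amp\`ere} if this current exists, and asked whether differences of convex functions (\emph{d.c.\ functions}) have this property. Pokorn\'y and Rataj \cite{PR} proved that they do, and are even strongly approximable (see Section~\ref{S-prel}). On this fact rests the theory of WDC sets, with its curvature measures \cite{PR}, kinematic formulas \cite{FPR} and smooth approximations \cite{CC}.

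Two questions lie behind this theory. The first is whether d.c.\ functions are the right class. There are other Monge-Amp\`ere functions, and one might hope for a larger class which is still closed under addition.

The second question goes back to Alexandrov \cite{Al}: how can a d.c.\ function be recognized from its values? For one variable the answer is classical \cite{RV}. If $I$ is a segment, the \emph{convexity} of $f$ on $I$ is
$$K(f,I)=\sup\sum_{i=1}^{n-1}\left|\frac{f(x_{i+1})-f(x_i)}{|x_{i+1}-x_i|}-\frac{f(x_i)-f(x_{i-1})}{|x_i-x_{i-1}|}\right|,$$
where $x_0,\dots,x_n$ are distinct consecutive points of $I$. A function of one variable is d.c.\ exactly when its convexity is locally finite. In several variables, the standard descriptions presuppose an auxiliary convex function which controls $f$; see \cite{VZ} and the surveys \cite{HU,BB}. Tests along individual curves have also been proposed \cite{Pr}.

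Our criterion sums the convexity over branching networks of segments. Let $d\geq2$. A \emph{polyhedral function} $u$ is a maximum of finitely many affine functions on $\er^d$. Its \emph{cells} are the maximal sets on which the subdifferential $\partial u$ is constant, and its \emph{edges} are the one-dimensional cells. An edge $e$ has the weight
$$m_u(e)=\H^{d-1}(\partial u(x)),\quad x\in e.$$
In the plane, the edges are the creases of $u$ and the weights are the jumps of its gradient. For a continuous function $f$ on an open convex set $\Omega\subset\er^d$, put
\begin{align*}
T_\Omega(f)&=\sup\Big\{\sum_e m_u(e)\,K(f,e\cap\Omega):\ u\text{ polyhedral},\ \Lip u\leq1\Big\},\\
\|f\|_\Omega&=\inf\{\Lip w:\ w:\er^d\to\er\text{ convex},\ w+f\text{ and }w-f\text{ convex on }\Omega\}.
\end{align*}
We prove in Section~\ref{S-net}:

\begin{theorem}\label{T1}
There is a constant $c_d$, depending only on $d$, such that
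$$c_d^{-1}\,T_\Omega(f)\leq\|f\|_\Omega\leq c_d\,T_\Omega(f)$$
for every open convex $\Omega\subset\er^d$ and every continuous $f:\Omega\to\er$. In particular, $f$ is d.c.\ on $\Omega$ if and only if $T_B(f)<\infty$ for every open ball $B$ with $\overline B\subset\Omega$.
\end{theorem}

The first question is answered in Section~\ref{S-MA}. Let $\K$ be the set of convex functions on $\er^d$ with the topology of locally uniform convergence. It is a complete metrizable space.

\begin{theorem}\label{T2}
For a locally Lipschitz function $f:\er^d\to\er$, the following are equivalent.
\begin{enumerate}
\item[(a)] $f$ is d.c.
\item[(b)] $f+u$ is strongly approximable for every $u\in\K$.
\item[(c)] $f+u$ is Monge-Amp\`ere for every $u\in\K$.
\item[(d)] $f+u$ is Monge-Amp\`ere for all $u$ from a non-meagre subset of $\K$.
\end{enumerate}
\end{theorem}

The implication (a)$\Rightarrow$(b) is the theorem of \cite{PR}; the new part is (d)$\Rightarrow$(a). It shows that the d.c.\ functions form the largest class of locally Lipschitz Monge-Amp\`ere functions which contains the convex functions and is closed under addition. For any other function, a generic convex perturbation has no gradient cycle.

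Both theorems are derived from a domination principle, proved in Section~\ref{S-dom}. It converts integral bounds against all Monge-Amp\`ere measures into a pointwise bound by the Hessian of a single function. The principle applies equally to the curvature tensor $R$ of a Riemannian manifold. Write $R^a$ for the $a$th exterior power of $R$. Its trace is, up to a constant, the density of the curvature measure $C_{d-2a}(M,\cdot)$; see Section~\ref{S-curv}.

\begin{theorem}\label{T3}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d\geq 2$ with sectional curvature at most $1$, injectivity radius at least $r>0$ and volume at most $V$. There are a constant $C=C(d,r,V)$ and a function $u\in C^\infty(M)$ such that $|\nabla u|\leq C$, the form $A=g+\Hess u$ is positive definite, and
\begin{equation}\label{E-dom}
|\sec(\omega)|\leq C\det(A|_\omega)\quad\text{for every tangent $2$-plane }\omega.
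\end{equation}
Moreover, $\int_M|R^a|\leq C$ whenever $2a\leq d$. Hence every curvature measure $C_k(M,\cdot)$ has total variation at most $C$.
\end{theorem}

Inequality \eqref{E-dom} says that the curvature is dominated by a Gauss-type expression, as for a hypersurface with second fundamental form $A$. The integral bound for $a=1$ is due to Fujioka \cite{Fj}. It parallels Petrunin's bound for the total scalar curvature under a lower curvature bound \cite{Pe}; see also \cite{LP}. The difficulty for large $a$ is that the sign of the sectional curvature does not determine the sign of the integrand \cite{Ge}. Theorem~\ref{T3} is the counterpart, for upper bounds and for total variations, of the conjecture in \cite{Ale} that all intrinsic volumes are bounded under a lower curvature bound. We do not prove that conjecture; see Problem~\ref{P-Ale}.

The idea of solving a Monge-Amp\`ere equation whose right-hand side is the density to be estimated is taken from Serre's compensated integrability \cite{Se}. The passage to one dominating object is close in spirit to Guth's endpoint multilinear Kakeya theorem \cite{Gu}. Mixed area measures were used by Weil \cite{We} to describe summands of convex bodies.

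\section{Preliminaries}\label{S-prel}

We write $\H^k$ for Hausdorff measure, $B(x,r)$ for the closed ball, and $\langle H,A\rangle=\tr(HA)$ for symmetric matrices. The cofactor matrix of $A$ is $\cof A$. For positive definite $A$, put
$$\|H\|_A=\max_{v\neq0}|H(v,v)|/A(v,v).$$

\subsection{Convex functions}
A function which is locally d.c.\ on an open convex set is d.c.\ on that set \cite{Ha}. If $w$ is convex on an open convex set $\Omega$ and $L$-Lipschitz there, its \emph{envelope}
$$x\mapsto\inf_{z\in\Omega}\big(w(z)+L|x-z|\big)$$
is convex and $L$-Lipschitz on $\er^d$, and agrees with $w$ on $\Omega$.

The Monge-Amp\`ere measure of $u\in\K$ is $\MA(u)(E)=\H^d(\partial u(E))$. It is weakly continuous on $\K$, and equals $\det D^2u\,dx$ for smooth $u$; see \cite{Fi}.

\subsection{Monge-Amp\`ere functions}
Let $U\subset\er^d$ be open, and denote points of $U\times\er^d$ by $(x,p)$.

\begin{definition}[Fu \cite{Fu1}]\label{D-MA}\rm
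A locally Lipschitz $f:U\to\er$ is \emph{Monge-Amp\`ere} if there is a locally integral $d$-current $[df]$ in $U\times\er^d$ without boundary such that
\begin{enumerate}
\item[(i)] $[df]$ vanishes on multiples of the form $\sum_i dx_i\wedge dp_i$;
\item[(ii)] the projection $(x,p)\mapsto x$ is proper on $\spt[df]$;
\item[(iii)] $[df](\phi\,dx_1\wedge\dots\wedge dx_d)=\int_U\phi(x,\nabla f(x))\,dx$ for all $\phi\in C_c^\infty(U\times\er^d)$.
\end{enumerate}
\end{definition}

The function $f$ is \emph{strongly approximable} if it is an $L^1_{\rm loc}$ limit of $C^2$ functions whose Hessians have all minors bounded in $L^1_{\rm loc}$. We use three results of \cite{Fu1}. The current $[df]$ is unique. Its support lies in the graph of the Clarke subdifferential of $f$. Every locally Lipschitz, strongly approximable function is Monge-Amp\`ere.

\subsection{Admissible functions}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d$ and diameter at most $D$. Determinants of forms on $T_xM$, or on its subspaces, are taken with respect to $g$. Integrals over $M$ are taken with respect to the volume. Put
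$$A_u=g+\Hess u,\qquad \A(M)=\{u\in C^\infty(M):\ A_u>0\}.$$
The set $\A(M)$ is convex, and every $u\in\A(M)$ satisfies
\begin{equation}\label{E-osc}
\max u-\min u\leq D^2/2,\qquad |\nabla u|\leq D.
\end{equation}
Indeed, $(u\circ\gamma)''>-1$ on every unit speed geodesic $\gamma$. Geodesics issuing from a maximum point give the first bound. The geodesic from $x$ in the direction $\nabla u(x)$, followed for time $|\nabla u(x)|$, gives $|\nabla u(x)|^2/2\leq\max u-\min u$.

\begin{theorem}[Delano\"e \cite{De}]\label{T-De}
For every positive $\phi\in C^\infty(M)$ there is $u\in\A(M)$ with $\det A_u=e^u\phi$.
\end{theorem}

\section{The domination principle}\label{S-dom}

Fix $k\in\{1,\dots,d\}$ and a positive continuous function $\theta$ on the bundle of $k$-dimensional subspaces $\omega$ of the tangent spaces of $M$. For a positive definite form $A$ on $T_xM$, define
\begin{equation}\label{E-q}
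q(x,A)=\max_{\omega\subset T_xM}\frac{\theta(\omega)}{\det(A|_\omega)}.
\end{equation}

\begin{proposition}\label{P-dom}
Suppose that $\alpha,\beta>0$ are such that every $u\in\A(M)$ satisfies
$$\int_M\det A_u\geq\alpha\quad\text{and}\quad\int_M q(x,A_u)\det A_u\leq\beta.$$
Then there is $v\in\A(M)$ with
$$\theta(\omega)\leq 32^k e^{D^2/2}\,\frac\beta\alpha\,\det(A_v|_\omega)\quad\text{for all }\omega.$$
\end{proposition}

\begin{proof}
Put $\kappa=q^{-1/k}$. As a function of $A$, it is a minimum of positive multiples of the functions $\det(A|_\omega)^{1/k}$. Hence it is concave, increasing and homogeneous of degree one. Define $\gamma>0$ by $\gamma^{-k}=e^{D^2/2}\beta/\alpha$, and let
$$h_u(x)=\min\{\kappa(x,A_u(x)),\gamma/2\}.$$
The map $u\mapsto h_u$ is concave. We have to find $v$ with $\kappa(x,A_v)\geq\gamma/32$ everywhere.

\emph{Step 1.} Let $\phi$ be a smooth positive probability density, and take $u$ from Theorem~\ref{T-De}. Since $\int e^u\phi\geq\alpha$, we get $e^u\geq\alpha e^{-D^2/2}$ from \eqref{E-osc}. Therefore
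$$\int_M q(x,A_u)\,\phi\leq\gamma^{-k}.$$
By Chebyshev's inequality, the set where $\kappa(x,A_u)<\gamma/2$ has $\phi$-measure at most $1/2$. Thus $\int h_u\phi\geq\gamma/4$. The functions $h_u$ are uniformly bounded, so approximation in $L^1$ gives
\begin{equation}\label{E-avg}
\sup_{u\in\A(M)}\int_M h_u\,\phi\geq\gamma/4\quad\text{for every probability density }\phi.
\end{equation}

\emph{Step 2.} The set
$$\mathcal C=\{h\in L^2(M):\ h\leq h_u\text{ for some }u\in\A(M)\}$$
is convex. Suppose that the constant $\gamma/4$ is not in its closure. Then there is a nonzero $\phi\in L^2(M)$ with $\sup_{h\in\mathcal C}\int h\phi<\frac\gamma4\int\phi$. Since $\mathcal C$ is stable under subtracting nonnegative functions, $\phi\geq0$. This contradicts \eqref{E-avg}. Consequently,
\begin{equation}\label{E-inf}
\inf_{u\in\A(M)}\int_M(\gamma/4-h_u)_+=0.
\end{equation}

\emph{Step 3.} We remove the exceptional set by a Riemannian mollification, as in \cite{GW}. Take smooth vector fields $X_1,\dots,X_n$ which span every tangent space, and put
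$$\Phi_s(x)=\exp_x\Big(\sum_js_jX_j(x)\Big),\quad s\in\er^n.$$
As $s\to0$, the maps $\Phi_s$ tend to the identity in $C^2$. We have
$$A_{u\circ\Phi_s}=\Phi_s^*A_u+(g-\Phi_s^*g)+du(\nabla d\Phi_s),$$
and $|\nabla u|\leq D$. Also, $\log\theta$ is uniformly continuous. Hence we can fix $\eps>0$, independent of $u$, such that for $|s|\leq\eps$, all $x\in M$ and all $u\in\A(M)$,
$$A_{u\circ\Phi_s}\geq\Phi_s^*A_u-g,\qquad \kappa(x,\Phi_s^*A_u)\geq\tfrac12\,\kappa(\Phi_s(x),A_u).$$
We may also assume that $s\mapsto\Phi_s(x)$ is a submersion near $B(0,\eps)$ for all $x$. Let $\nu$ be the uniform probability on $B(0,\eps)$. Its image under $s\mapsto\Phi_s(x)$ has a density bounded by a constant $C_\eps$ independent of $x$.

Put $v=\frac12\int u\circ\Phi_s\,d\nu(s)$. Then
$$A_v=\tfrac12g+\tfrac12\int A_{u\circ\Phi_s}\,d\nu\geq\tfrac12\int\Phi_s^*A_u\,d\nu>0.$$
By the concavity of $\kappa$, for every $x$,
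$$\kappa(x,A_v)\geq\frac14\int h_u(\Phi_s(x))\,d\nu(s)\geq\frac14\Big(\frac\gamma4-C_\eps\int_M(\gamma/4-h_u)_+\Big).$$
By \eqref{E-inf}, the right-hand side is at least $\gamma/32$ for a suitable $u$.
\end{proof}

\section{Convexity along polyhedral networks}\label{S-net}

In this section, $C_d$ denotes constants which depend only on $d$. We need a smooth version of $T_\Omega$. For $f$ continuous on $\Omega$, let
$$S_\Omega(f)=\sup\int_\Omega f\sum_{i,j}\partial_i\partial_j\big(\phi\,(\cof D^2u)_{ij}\big)\,dx.$$
The supremum is over $\phi\in C_c^\infty(\Omega)$ with $|\phi|\leq1$ and smooth $u\in\K$ with $\Lip u\leq1$. If $f$ is smooth, then $S_\Omega(f)=\sup_u\int_\Omega|\langle D^2f,\cof D^2u\rangle|$. Mollifying the envelope and using Fatou's lemma, we get in this case
\begin{equation}\label{E-S}
\int_\Omega|\langle D^2f,\cof D^2u\rangle|\leq L^{d-1}S_\Omega(f)
\end{equation}
for every smooth convex $u$ with $|\nabla u|\leq L$ on $\Omega$.

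The quantities $S$, $T$ and $\|\cdot\|$ are unchanged by translations and by the scaling $f(x)\mapsto f(\lambda x)/\lambda$, when the domain is transformed accordingly. Let $f_\eps$ be the standard mollification of $f$, which is an average of translates. If $\Omega'+B(0,\eps)\subset\Omega$, the triangle inequality gives
\begin{equation}\label{E-moll}
S_{\Omega'}(f_\eps)\leq S_\Omega(f),\qquad T_{\Omega'}(f_\eps)\leq T_\Omega(f).
\end{equation}

\begin{lemma}\label{L-edge}
\begin{enumerate}
\item[(i)] If $f$ is smooth, then $S_\Omega(f)\leq T_\Omega(f)$.
\item[(ii)] If $f$ is continuous, then $T_\Omega(f)\leq C_d\|f\|_\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi\in\K$ be smooth, let $t\geq0$, and let $u$ be polyhedral. On a $j$-dimensional cell $F$, the subdifferential of $u$ is a fixed polytope $\partial u(F)$ of dimension $d-j$, orthogonal to $F$. Since $\partial(u+t\psi)=\partial u(F)+t\nabla\psi$ on $F$, Fubini's theorem and the area formula give
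$$\MA(u+t\psi)(E)=t^j\,\H^{d-j}(\partial u(F))\int_E\det(D^2\psi|_F)\,d\H^j,\quad E\subset F.$$
Thus $\MA(u+t\psi)$ is a polynomial in $t$ of degree at most $d$, with nonnegative measures as coefficients. The coefficient of $t$ is
$$\mu(u,\psi)=\sum_em_u(e)\,\partial_e^2\psi\;\H^1|_e,$$
where $\partial_e$ is the derivative in a unit direction of $e$. For smooth $u\in\K$, the measure $\MA(u+t\psi)$ is also such a polynomial, and the coefficient of $t$ is $\mu(u,\psi)=\langle D^2\psi,\cof D^2u\rangle\,dx$.

(i) Let $u\in\K$ be smooth and $1$-Lipschitz. Maxima of finitely many of its tangent affine functions give polyhedral $1$-Lipschitz functions $u_n\to u$. By the weak continuity of $\MA$ and polynomial interpolation in $t$, we have $\mu(u_n,\psi)\to\mu(u,\psi)$ weakly.

Let $\phi\in C_c^\infty(\Omega)$ with $|\phi|\leq1$. Near $\spt\phi$, the function $f$ is a difference of two smooth elements of $\K$. Hence
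$$\int\phi\,\langle D^2f,\cof D^2u\rangle=\lim_n\sum_em_{u_n}(e)\int_e\phi\,\partial_e^2f\,d\H^1\leq T_\Omega(f),$$
because $K(f,e\cap\Omega)=\int_{e\cap\Omega}|\partial_e^2f|\,d\H^1$.

(ii) Let $w\in\K$ be $L$-Lipschitz, $L>0$, with $w\pm f$ convex on $\Omega$. Then $K(f,e\cap\Omega)\leq K(w,e)$ for every edge $e$. Let $u$ be polyhedral and $1$-Lipschitz. The subgradients of $u+w_\eps/L$ lie in $B(0,2)$, so
$$\sum_em_u(e)K(w_\eps,e)=\mu(u,w_\eps)(\er^d)\leq L\,\MA(u+w_\eps/L)(\er^d)\leq L\,\H^d(B(0,2)).$$
Convexity is lower semicontinuous under pointwise convergence, so we may let $\eps\to0$.
\end{proof}

The expression $\langle H,\cof A\rangle$ sees only the trace of $H$ relative to $A$. Rapid oscillations of $A$ recover the whole of $H$.

\begin{lemma}\label{L-osc}
Let $f$ be smooth on a bounded open convex set $\Omega$. Let $u\in\K$ be smooth, with $A=D^2u>0$ and $|\nabla u|\leq L$ on $\Omega$. Then
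$$\int_\Omega\|D^2f\|_A\det A\leq C_dL^{d-1}S_\Omega(f).$$
\end{lemma}

\begin{proof}
Put $H=D^2f$, and fix $\eta>0$ and a compact set $E\subset\Omega$. Cover $E$, up to a null set, by finitely many small disjoint open cubes $Q_n$ with closures in $\Omega$. At the centre of $Q_n$, choose $v_n$ with $A(v_n,v_n)=1$ and $|H(v_n,v_n)|=\|H\|_A$, and put $z_n=Av_n$. If the cubes are small enough, the field $v=A^{-1}z_n$ satisfies
$$0<z_n\cdot v\leq2,\qquad |H(v,v)|\geq\|H\|_A-\eta\qquad\text{on }Q_n.$$
Take $\chi_n\in C_c^\infty(Q_n)$ with $0\leq\chi_n\leq1$, and define
$$u_\lambda=u-\frac1{4\lambda^2}\sum_n\chi_n\cos(\lambda z_n\cdot x).$$
On $Q_n$ we have
$$D^2u_\lambda=A+t\,z_n\otimes z_n+O(1/\lambda),\qquad t=\tfrac14\chi_n\cos(\lambda z_n\cdot x).$$
Since $|t|\,z_n\cdot v\leq\frac12$, we have $A+t\,z_n\otimes z_n\geq A/2$. For large $\lambda$, therefore, $u_\lambda$ is convex and $|\nabla u_\lambda|\leq2L$ on $\Omega$. The identity
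$$\cof(A+t\,z_n\otimes z_n)=(1+t\,z_n\cdot v)\cof A-t\,(\det A)\,v\otimes v$$
gives, on $Q_n$,
$$|t|\,|H(v,v)|\det A\leq\tfrac32|\langle H,\cof A\rangle|+|\langle H,\cof D^2u_\lambda\rangle|+O(1/\lambda).$$
Integrate, apply \eqref{E-S} to $u$ and $u_\lambda$, and let $\lambda\to\infty$. As $|\cos|$ has mean value $2/\pi$, we obtain
$$\frac1{2\pi}\sum_n\int\chi_n(\|H\|_A-\eta)\det A\leq\big(\tfrac32+2^{d-1}\big)L^{d-1}S_\Omega(f).$$
Now let $\chi_n$ increase to the indicator of $Q_n$, then let $\eta\to0$, and finally let $E$ exhaust $\Omega$.
\end{proof}

\begin{proposition}\label{P-dc}
Every continuous $f$ on an open convex set $\Omega$ satisfies
$$\|f\|_\Omega\leq C_d\min\{S_\Omega(f),T_\Omega(f)\}.$$
\end{proposition}

\begin{proof}
Denote the minimum by $m$, and assume it is finite. Take bounded open convex sets $\Omega'$, $\Omega''$ with $\overline{\Omega'}\subset\Omega''$ and $\overline{\Omega''}\subset\Omega$. For small $\eps$, Lemma~\ref{L-edge}(i) and \eqref{E-moll} give $S_{\Omega''}(f_\eps)\leq m$. We claim that
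\begin{equation}\label{E-claim}
\|f_\eps\|_{\Omega'}\leq C_d\,m.
\end{equation}

By translating and scaling, we may assume that $\overline{\Omega''}\subset(0,1)^d$. We regard $\Omega''$ as a subset of the flat torus $M=\er^d/\mathbb Z^d$. Choose $\chi\in C_c(\Omega'')$ with $0\leq\chi\leq1$ and $\chi=1$ on $\Omega'$, and fix $\eta>0$. We apply Proposition~\ref{P-dom} with $k=1$ and
$$\theta(x,\er v)=\chi(x)\,|D^2f_\eps(x)(v,v)|+\eta,\quad|v|=1.$$

Let $u\in\A(M)$. Minors of positive order of the Hessian of a periodic function have mean zero. Hence
$$\int_M\det A_u=1,\qquad\int_M\tr\cof A_u=d.$$
The function $\tilde u=|x|^2/2+u$ is convex on $\er^d$ and has Hessian $A_u$. By \eqref{E-osc}, it satisfies $|\nabla\tilde u|\leq2\sqrt d$ on the unit cube. Since
$$q(x,A)\leq\chi\|D^2f_\eps\|_A+\eta\tr A^{-1},$$
Lemma~\ref{L-osc} yields $\int_Mq(x,A_u)\det A_u\leq C_d(m+\eta)$.

Proposition~\ref{P-dom} now provides $u\in\A(M)$ with
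$$\pm D^2f_\eps\leq C_d(m+\eta)\,D^2\tilde u\quad\text{on }\Omega'.$$
Take for $w$ the envelope of $C_d(m+\eta)\,\tilde u|_{\Omega'}$. Then $w\pm f_\eps$ are convex on $\Omega'$, and letting $\eta\to0$ proves \eqref{E-claim}.

Finally, normalize the functions $w$ by $w(0)=0$, let $\eps\to0$, and let $\Omega'$ exhaust $\Omega$. By the Arzel\`a-Ascoli theorem we obtain $w\in\K$ with $\Lip w\leq C_dm$ such that $w\pm f$ are convex on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The two inequalities are Lemma~\ref{L-edge}(ii) and Proposition~\ref{P-dc}. If $f=f_1-f_2$ with $f_1,f_2$ convex on $\Omega$, and $\overline B\subset\Omega$, then the envelope of $(f_1+f_2)|_B$ shows that $\|f\|_B<\infty$. Conversely, if $\|f\|_B<\infty$ for all such balls, then $f=(w+f)-w$ is locally d.c., and hence d.c.
\end{proof}

\section{Convex perturbations of Monge-Amp\`ere functions}\label{S-MA}

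\begin{lemma}\label{L-shear}
Let $F$ be Monge-Amp\`ere on an open ball $B$, let $u\in C^\infty(\er^d)$ and $\phi\in C_c^\infty(B)$. Then $F+tu$ is Monge-Amp\`ere on $B$ for all $t\in\er$, and
$$\Lambda(t)=[d(F+tu)]\big(\phi(x)\,dp_1\wedge\dots\wedge dp_d\big)$$
is a polynomial of degree at most $d$. Its coefficient of $t^{d-1}$ is
$$\int_BF\sum_{i,j}\partial_i\partial_j\big(\phi\,(\cof D^2u)_{ij}\big)\,dx.$$
\end{lemma}

\begin{proof}
By condition (ii) of Definition~\ref{D-MA}, gradient cycles can be evaluated on forms which have compact support only in $x$. The diffeomorphism $(x,p)\mapsto(x,p+t\nabla u(x))$ preserves the symplectic form and the coordinate $x$. The image of $[dF]$ under it therefore satisfies Definition~\ref{D-MA} for $F+tu$. By uniqueness,
$$\Lambda(t)=[dF]\Big(\phi\bigwedge_{i=1}^d\big(dp_i+t\,d(\partial_iu)\big)\Big).$$
Let $\vartheta_{ij}$ be the form obtained from $dx_1\wedge\dots\wedge dx_d$ by replacing $dx_j$ with $dp_i$. The coefficient of $t^{d-1}$ is
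$$\sum_{i,j}[dF]\big(\phi\,(\cof D^2u)_{ij}\,\vartheta_{ij}\big).$$
For $\psi\in C_c^\infty(B)$, the form $\psi\vartheta_{ij}+p_i\,\partial_j\psi\,dx_1\wedge\dots\wedge dx_d$ is the differential of $\pm\psi p_i\bigwedge_{l\neq j}dx_l$. Since $[dF]$ is a cycle, condition (iii) gives
$$[dF](\psi\vartheta_{ij})=-\int\partial_iF\,\partial_j\psi=\int F\,\partial_i\partial_j\psi.$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The implication (a)$\Rightarrow$(b) is \cite[Theorem~1.1]{PR}, applied to $f+u$. Next, (b)$\Rightarrow$(c) was recalled in Section~\ref{S-prel}, and (c)$\Rightarrow$(d) is Baire's theorem.

Assume (d), and fix an open ball $B$. For $n\in\mathbb N$, let $\K_n$ consist of all $u\in\K$ such that $f+u$ is Monge-Amp\`ere on $B$ and its gradient cycle over $B$ has mass at most $n$. By (d), the union of the sets $\K_n$ is not meagre.

Each $\K_n$ is closed. Indeed, let $u_j\in\K_n$ converge to $u$. The functions $f+u_j$ are uniformly Lipschitz on $B$, and their gradients converge almost everywhere to that of $f+u$. The cycles $[d(f+u_j)]$ have bounded mass and are supported in a fixed set $B\times B(0,L)$. By the Federer-Fleming compactness theorem \cite{Fe}, a subsequence converges to a locally integral cycle in $B\times\er^d$ of mass at most $n$. This cycle satisfies (i)--(iii) for $f+u$, so $u\in\K_n$.

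It follows that some $\K_n$ has an interior point $u_0$. Smooth functions are dense in $\K$, so we may take $u_0$ smooth. There is $t_0>0$ such that $u_0+tu\in\K_n$ whenever $0\leq t\leq t_0$ and $u\in\K$ is $1$-Lipschitz with $u(0)=0$.

Apply Lemma~\ref{L-shear} to $F=f+u_0$, a smooth such $u$, and $|\phi|\leq1$. We get $|\Lambda|\leq n$ on $[0,t_0]$. The coefficients of $\Lambda$ are therefore bounded in terms of $n$, $t_0$ and $d$ only. This means that $S_B(F)<\infty$. By Proposition~\ref{P-dc}, $F$ is d.c.\ on $B$, and so is $f=F-u_0$. As $B$ was arbitrary, $f$ is d.c.
\end{proof}

\begin{remark}\rm
Smooth perturbations do not suffice in (c). Let $f(x)=x_1\sin\log\log(1/|x|)$ near the origin, with $f(0)=0$, extended smoothly to the rest of $\er^d$. This function is locally Lipschitz and lies in $W^{2,d}_{\rm loc}$. Hence $f+u$ is strongly approximable, by mollification, for every smooth $u$. But $f$ has no one-sided derivative at $0$ in the direction of the first axis, so it is not d.c.
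\end{remark}

\section{A Bochner formula for families of minima}\label{S-Boch}

We return to a closed connected manifold $(M,g)$ of diameter at most $D$. Our convention is $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $R(X,Y,Z,W)=\langle R(X,Y)W,Z\rangle$. Thus $R(X,Y,X,Y)$ is the sectional curvature when $X,Y$ are orthonormal.

Let $y=(y_1,\dots,y_N):M\to\er^N$ be an immersion with differential $P$. Define
$$Z_k=(P^*P)^{-1}\nabla y_k,\qquad\Gamma(v,w)=\sum_k\Hess y_k(v,w)\,Z_k.$$
We have the first of the following identities, and differentiating it gives the second:
\begin{equation}\label{E-frame}
\sum_kdy_k(v)\,Z_k=v,\qquad\sum_kdy_k(v)\,\nabla_wZ_k=-\Gamma(v,w).
\end{equation}

Given $F_0\in C^\infty(M)$, put $F_\xi=F_0+\xi\cdot y$ for $\xi\in\er^N$. For $x\in M$, the set
$$E_x=\{\xi:\ \nabla F_\xi(x)=0\}$$
is an affine subspace of dimension $N-d$. On the bundle formed by these subspaces, $P^*d\xi=-\Hess F_\xi\,dx$. The area formula for the projection $(x,\xi)\mapsto\xi$ therefore reads
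\begin{equation}\label{E-area}
\int_{\er^N}\sum_{x:\,\xi\in E_x}h(x,\xi)\,d\xi=\int_M\int_{E_x}h(x,\xi)\,\frac{|\det\Hess F_\xi(x)|}{\sqrt{\det P^*P}}\,d\H^{N-d}(\xi)\,dx
\end{equation}
for Borel functions $h\geq0$.

The next lemma expresses a trace of the curvature as a divergence in the parameter $\xi$.

\begin{lemma}\label{L-Boch}
Let $\xi\mapsto x(\xi)$ be a smooth map on an open subset of $\er^N$, such that $x(\xi)$ is a critical point of $F_\xi$ at which $Q=\Hess F_\xi$ is positive definite. Let $e_1,\dots,e_d$ be a $Q$-orthonormal basis at $x(\xi)$, and put
$$\sigma=\sum_{i,j}R(e_i,e_j,e_i,e_j),\qquad U=\sum_i\Gamma(e_i,e_i).$$
These do not depend on the basis, and with $\partial_k=\partial/\partial\xi_k$,
$$\sigma=-\sum_{k,l}\partial_k\partial_l\langle Z_k,Z_l\rangle+2\sum_k\partial_k\langle U,Z_k\rangle+\sum_{i,j}|\Gamma(e_i,e_j)|^2-|U|^2.$$
\end{lemma}

\begin{proof}
Let $V_k=\partial_kx$, and let $D_k$ be the covariant derivative along the map $x(\cdot)$ with respect to $\xi_k$. Differentiating $\nabla F_\xi(x(\xi))=0$ gives $Q(V_k,\cdot)=-dy_k$, that is,
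$$V_k=-\sum_idy_k(e_i)\,e_i.$$
Substituting this and using \eqref{E-frame}, we obtain
\begin{gather*}
\sum_kD_kZ_k=U,\qquad\sum_{k,l}\langle D_kZ_l,D_lZ_k\rangle=\sum_{i,j}|\Gamma(e_i,e_j)|^2,\\
\sum_{k,l}\langle R(V_k,V_l)Z_k,Z_l\rangle=\sum_{i,j}\langle R(e_i,e_j)e_i,e_j\rangle=-\sigma.
\end{gather*}
By the product rule,
$$\partial_k\partial_l\langle Z_k,Z_l\rangle=\langle D_kD_lZ_k,Z_l\rangle+\langle D_lZ_k,D_kZ_l\rangle+\langle D_kZ_k,D_lZ_l\rangle+\langle Z_k,D_kD_lZ_l\rangle.$$
Sum over $k,l$ and use $D_kD_lZ_k=D_lD_kZ_k+R(V_k,V_l)Z_k$. This gives
$$\sum_{k,l}\partial_k\partial_l\langle Z_k,Z_l\rangle=2\sum_k\langle D_kU,Z_k\rangle-\sigma+\sum_{i,j}|\Gamma(e_i,e_j)|^2+|U|^2.$$
It remains to note that $\sum_k\langle D_kU,Z_k\rangle=\sum_k\partial_k\langle U,Z_k\rangle-|U|^2$.
\end{proof}

\begin{definition}\rm
Functions $y_1,\dots,y_N\in\A(M)$ form a \emph{$\delta$-spanning family} if for every unit tangent vector $v$ there is $j$ with $dy_j(v)\leq-\delta$.
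\end{definition}

For such a family, the convex hull of the vectors $\nabla y_j(x)$ contains the ball of radius $\delta$ in $T_xM$. By \eqref{E-osc}, we also have
\begin{equation}\label{E-P}
\delta|v|\leq|Pv|\leq D\sqrt N\,|v|.
\end{equation}
From now on, $q$ is defined by \eqref{E-q} with $k=2$ and $\theta=1+|\sec|$.

\begin{proposition}\label{P-loc}
Suppose that $\sec\leq1$ and that $M$ has a $\delta$-spanning family of $N$ functions. There are $\rho,C>0$, depending only on $d,D,N,\delta$, such that
$$\int_{B(x_0,\rho)}\big(\det(g+A_u)+q(x,A_u)\det A_u\big)\leq C$$
for all $x_0\in M$ and $u\in\A(M)$.
\end{proposition}

\begin{proof}
Subtract constants so that $y(x_0)=0$. Put
$$b=5+\frac{D(1+5N)}\delta,\qquad\lambda=\frac{2+N(b+4)}{\delta^2},\qquad\rho=\frac1{4D\lambda}.$$
Then $|\lambda y_j|\leq1$ on $B(x_0,4\rho)$. Following Perelman's construction of strictly concave functions \cite{Per}, we add a quadratic term and consider
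$$F_\xi=u+\frac\lambda2|y|^2+\xi\cdot y.$$
With $\zeta_j=\xi_j+\lambda y_j$, we have $\nabla F_\xi=\nabla u+\sum_j\zeta_j\nabla y_j$ and
$$\Hess F_\xi=A_u+\sum_j\zeta_jA_{y_j}-\Big(1+\sum_j\zeta_j\Big)g+\lambda\sum_jdy_j^2.$$
If $\xi\in[2,b+3]^N$, then $1\leq\zeta_j\leq b+4$ on $B(x_0,4\rho)$. By \eqref{E-P} and the choice of $\lambda$,
\begin{equation}\label{E-Q}
\Hess F_\xi\geq g+A_u+\sum_jA_{y_j}\quad\text{on }B(x_0,4\rho).
\end{equation}

\emph{Step 1: the minima fill a ball.} Let $\Xi_0$ be the compact set of all $\xi\in[3,b+2]^N$ for which $F_\xi$ has a critical point in $B(x_0,\rho)$. Take $x\in B(x_0,\rho)$. The vector $-\nabla u-5\sum_j\nabla y_j$ at $x$ has norm at most $D(1+5N)$. It is therefore a combination of the $\nabla y_j$ with coefficients in $[0,b-5]$. So $\nabla u+\sum_j\zeta_j\nabla y_j=0$ at $x$ for some $\zeta\in[5,b]^N$, and $E_x$ meets $[4,b+1]^N$. It follows that
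\begin{equation}\label{E-fill}
E_x\cap\Xi_0\text{ contains an $(N-d)$-dimensional ball of radius }1.
\end{equation}

\emph{Step 2: the minima persist.} Let $\Xi$ be the open $\eta$-neighbourhood of $\Xi_0$, where $\eta=\min\{1,\rho/(10D\sqrt N)\}$. Minimizing geodesics between points of $B(x_0,2\rho)$ stay in $B(x_0,4\rho)$. By \eqref{E-Q}, for $\xi\in\Xi$ the function $F_\xi$ has at most one critical point in $B(x_0,2\rho)$.

Given $\xi\in\Xi$, choose $\xi'\in\Xi_0$ with $|\xi-\xi'|<\eta$, and let $x'\in B(x_0,\rho)$ be the critical point of $F_{\xi'}$. By \eqref{E-Q}, $F_{\xi'}\geq F_{\xi'}(x')+\rho^2/2$ at the points whose distance from $x_0$ is $2\rho$. On the other hand, $|F_\xi-F_{\xi'}|\leq\rho^2/5$ on $B(x_0,2\rho)$. Hence $F_\xi$ attains its minimum over $B(x_0,2\rho)$ at a point $x(\xi)$ with $\dist(x(\xi),x_0)<2\rho$. By uniqueness and the implicit function theorem, $x(\xi)$ is smooth on $\Xi$.

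\emph{Step 3: integration.} We use the notation of Lemma~\ref{L-Boch}. By \eqref{E-Q}, $-Q\leq\Hess y_k\leq Q$. Together with \eqref{E-P}, this gives
$$|Z_k|\leq1/\delta,\qquad|\Gamma(e_i,e_j)|\leq\sqrt N/\delta.$$
Choose $\psi\in C_c^\infty(\Xi)$ with $0\leq\psi\leq1$ and $\psi=1$ on $\Xi_0$, whose first two derivatives are bounded in terms of $N$ and $\eta$. Multiply the formula of Lemma~\ref{L-Boch} by $\psi$ and move the derivatives $\partial_k$ onto $\psi$. We get
$$\Big|\int\psi\,\sigma\,d\xi\Big|\leq C.$$

Since $Q\geq g$ and $\sec\leq1$, all the numbers $R(e_i,e_j,e_i,e_j)$ are at most $1$. Hence
$$|R(e_1,e_2,e_1,e_2)|\leq1+\sum_{i\neq j}\big(1-R(e_i,e_j,e_i,e_j)\big)\leq1+d^2-\sigma.$$
Every plane is spanned by the first two vectors of some $Q$-orthonormal basis, and $\det(Q|_\omega)\geq1$. Thus $1+q(x(\xi),Q)\leq d^2+3-\sigma$, and
$$\int_{\Xi_0}\big(1+q(x(\xi),Q)\big)\,d\xi\leq\int\psi\,(d^2+3-\sigma)\,d\xi\leq C.$$

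The ratio $\det A/\det(A|_\omega)$ is the determinant of the form induced by $A$ on $T_xM/\omega$, so it increases with $A$. Therefore $q(x,A)\det A$ increases with $A$, and \eqref{E-Q} gives
$$(1+q(x,Q))\det Q\geq\det(g+A_u)+q(x,A_u)\det A_u.$$
The assertion now follows from \eqref{E-area}, \eqref{E-P} and \eqref{E-fill}.
\end{proof}

The lower bound required in Proposition~\ref{P-dom} comes from the Alexandrov-Bakelman-Pucci argument; cf.\ \cite{Ca}.

\begin{lemma}\label{L-ABP}
If $M$ has a $\delta$-spanning family of $N$ functions, then $\int_M\det A_u\geq\alpha$ for all $u\in\A(M)$, where $\alpha=\alpha(d,N,\delta)>0$.
\end{lemma}

\begin{proof}
Take $F_\xi=u+\xi\cdot y$ with $\xi\in[-1/N,0]^N$. At a minimum point of $F_\xi$,
$$0\leq\Hess F_\xi\leq\Hess u+\sum_j|\xi_j|\,g\leq A_u.$$
Apply \eqref{E-area} to the indicator of the set of pairs $(x,\xi)$ such that $\xi$ lies in this cube and $x$ minimizes $F_\xi$. With \eqref{E-P}, we obtain $N^{-N}\leq C(d,N)\,\delta^{-d}\int_M\det A_u$.
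\end{proof}

\section{Curvature measures under an upper curvature bound}\label{S-curv}

Let $R_{ijkl}$ be the components of $R$ in an orthonormal basis. For index sets $I=\{i_1<\dots<i_{2a}\}$ and $J=\{j_1<\dots<j_{2a}\}$, the components of $R^a$ are
$$(R^a)_{I,J}=\frac1{4^aa!}\sum_{\pi,\tau}\operatorname{sgn}\pi\operatorname{sgn}\tau\prod_{n=1}^aR_{i_{\pi(2n-1)}i_{\pi(2n)}j_{\tau(2n-1)}j_{\tau(2n)}},$$
where $\pi,\tau$ run over the permutations of $\{1,\dots,2a\}$. The curvature measures of $M$ are
$$C_{d-2a}(M,E)=(2\pi)^{-a}\int_E\sum_I(R^a)_{I,I},$$
and $C_k(M,\cdot)=0$ if $d-k$ is odd. By Weyl's theorem \cite{Wey}, they agree with the curvature measures of any smooth isometric image of $M$ in a Euclidean space.

\begin{proof}[Proof of Theorem~\ref{T3}]
We may assume $r\leq1$. All constants below depend only on $d,r,V$.

By G\"unther's comparison theorem, a ball of radius $s<r$ has volume at least $c(d)s^d$. For each $s>0$, therefore, $M$ is covered by a number of balls of radius $s$ which is bounded in terms of $d,r,V,s$. In particular, the diameter is bounded by a constant $D$, and there is an $(r/100)$-net $p_1,\dots,p_N$ with $N$ bounded.

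Fix a smooth nondecreasing function $\varphi$ on $[0,\infty)$ which equals $t^2/2$ for $t\leq r/2$ and is constant for $t\geq3r/4$. Put $z_j=\varphi(\dist(\cdot,p_j))$. By the Hessian comparison theorem, $\dist(\cdot,p_j)$ is smooth with nonnegative Hessian wherever it lies in $(0,r)$. Hence $z_j$ is smooth, it is convex on $B(p_j,r/2)$, and $\Hess z_j>-\Lambda g$ on $M$ with $\Lambda=1+\max|\varphi''|$. Thus $y_j=z_j/\Lambda\in\A(M)$.

Let $v$ be a unit vector at $x$, let $p=\exp_x(rv/4)$, and choose $j$ with $\dist(p,p_j)\leq r/100$. The geodesic from $x$ to $p$ lies in $B(p_j,r/2)$. By convexity,
$$\frac r4\,dz_j(v)\leq z_j(p)-z_j(x)\leq\tfrac12\big((0.01r)^2-(0.24r)^2\big),$$
so $dz_j(v)\leq-r/10$. The functions $y_j$ thus form a $\delta$-spanning family with $\delta=r/(10\Lambda)$.

Cover $M$ by a bounded number of the balls from Proposition~\ref{P-loc}. For all $u\in\A(M)$ we get
\begin{equation}\label{E-glob}
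\int_M\det(g+A_u)\leq C,\qquad\int_Mq(x,A_u)\det A_u\leq C.
\end{equation}
Together with Lemma~\ref{L-ABP}, this verifies the hypotheses of Proposition~\ref{P-dom}. We obtain $u\in\A(M)$ satisfying \eqref{E-dom}, and $|\nabla u|\leq D$ by \eqref{E-osc}.

Fix a point and a $g$-orthonormal basis which diagonalizes $A=A_u$, with eigenvalues $\lambda_1,\dots,\lambda_d$. By \eqref{E-dom}, $|R(v,w,v,w)|\leq C$ for all $A$-orthonormal pairs $v,w$. Polarization in an $A$-orthonormal basis gives
$$|R_{ijkl}|\leq C'\sqrt{\lambda_i\lambda_j\lambda_k\lambda_l}.$$
Each term of $(R^a)_{I,J}$ uses every index of $I$ and every index of $J$ exactly once. Hence
$$|(R^a)_{I,J}|\leq C''\Big(\prod_{i\in I}\lambda_i\prod_{j\in J}\lambda_j\Big)^{1/2}\leq C''\det(g+A).$$
The first estimate in \eqref{E-glob} completes the proof.
\end{proof}

\section{Open problems}

\begin{problem}\label{P-Ale}\rm
Does the bound on $\int_M|R^a|$ hold under a lower bound on sectional curvature and an upper bound on the diameter? This would imply the conjecture in \cite{Ale}. Proposition~\ref{P-loc} uses only that the curvature bound is one-sided. What is missing is a spanning family with uniform constants, which cannot be expected near sharp cone points or under collapse.
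\end{problem}

\begin{problem}\rm
Suppose that manifolds as in Theorem~\ref{T3} converge to a singular space in the Gromov-Hausdorff sense. By the theorem, their curvature measures have weakly convergent subsequences. Are the limits determined by the limit space for all $k$?
\end{problem}

\begin{problem}\rm
Is there a version of Theorem~\ref{T2} for sets? Let $A\subset\er^d$ be compact, with a Lipschitz function which vanishes exactly on $A$, is positive elsewhere and has $0$ as a weakly regular value in the sense of \cite{PR}. If the graph of $u|_A$ admits a normal cycle for every convex $u$, must $A$ be a WDC set?
\end{problem}

\end{document}
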